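\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stationary measures and Hecke algebras]{Stationary Measures of Particle Systems Coming from Hecke Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liggett (1976) classified the stationary measures of ASEP on $\Z$, using that the Bernoulli product measures are among them. We classify the stationary measures of all periodic finite range particle systems built from Mallows shuffles, for any asymmetry $q\in[0,1)$ and any number of species. These systems are random walks on Hecke algebras. They include ASEP$(q,M)$ and ASEP with periodic bond rates, whose translation-invariant stationary measures are not explicit.

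Every extremal stationary measure turns out to be a monotone image of one of two measures. The first is translation-invariant and depends on the system. The second is the Mallows measure on permutations of $\Z$, which is the same for all systems. In particular, there is exactly one equilibrium of each density, and the only stationary shocks are the blocking measures.

The proof combines an approximate variational formula, the strict concavity of the flux, which we also establish, and an entropy estimate for shifts of time.
\end{abstract}

\maketitle

\section{Introduction}

Fix $q\in[0,1)$. Weighting a permutation of $n$ letters by $q$ raised to its number of inversions, and normalizing, one obtains the Mallows measure \cite{Mal57}. Gnedin-Olshanski \cite{GO12} constructed its analog $\cM_0$ on permutations of $\Z$. This measure and its shifts $\cM_c$ are reversible for the infinite-species asymmetric simple exclusion process (ASEP). They are also stationary for the other particle systems that arise as random walks on Hecke algebras (Bufetov \cite{Buf20}). Bufetov-Chen \cite{BC24} found a mixture of the shifts, the Mallows product measure, for which many observables have product formulas, and applied it as a blocking measure shared by all such systems.

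Which other stationary measures do these systems have? For the one-species ASEP, Liggett \cite{Lig76} proved that the extremal ones are the Bernoulli product measures and the blocking measures. The translation-invariant stationary measures of the multi-species ASEP are also well understood, see \cite{FKS91,AAV11,Mar20}. All this rests on explicit formulas, which disappear in the simplest other examples, such as ASEP with periodic bond rates and the process ASEP$(q,M)$ of \cite{CGRS16}. There even the existence of an equilibrium with a prescribed density is a problem. The general theory of Bahadoran-Guiol-Ravishankar-Saada \cite[Proposition 3.1]{BGRS06} provides one only for densities in an unspecified closed set. The problem goes back to the work of Sepp\"al\"ainen \cite{Sep99} on ASEP$(0,M)$, which is the totally asymmetric $K$-exclusion process with $K=M$. We know of no earlier classification of the stationary measures of these systems.

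In this paper we answer the question for the following class. Each site of $\Z$ carries a particle with a type in $[0,1]$. To \emph{shuffle} a finite interval means to rearrange its particles according to the Mallows measure. A \emph{move} is a finite sequence of intervals, which are shuffled one after another. A \emph{Hecke system} consists of a period $M$ and finitely many moves with positive rates. These moves and their translates by $M\Z$ are performed at the given rates. We only require that every pair $\{x,x+1\}$ lies in an interval of some move. Translation invariance will always refer to the shift by $M$.

Our main result says that two measures account for all stationary measures.

\begin{theorem}[Theorem \ref{thm:multi}]\label{intro:multi}
Every Hecke system has a translation-invariant stationary measure $\cU$ on $[0,1]^\Z$ such that its extremal stationary measures are exactly the following:
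\begin{enumerate}
\item the laws of $(\phi(U_x))_{x\in\Z}$, where $U\sim\cU$ and $\phi:[0,1]\to[0,1]$ is non-decreasing;
\item the laws of $(\psi(\omega(x)))_{x\in\Z}$, where $\omega\sim\cM_0$ and $\psi:\Z\to[0,1]$ is non-decreasing.
\end{enumerate}
\end{theorem}

In particular, every stationary measure on permutations of $\Z$ is a mixture of the measures $\cM_c$ (Corollary \ref{cor:perm}). Thus the Gnedin-Olshanski list remains complete when $q$-exchangeability is weakened to stationarity under any one Hecke system.

The core of Theorem \ref{intro:multi} is its one-species case, which extends Liggett's theorem.

\begin{theorem}[Proposition \ref{prop:ti} and Theorem \ref{thm:one}]\label{intro:one}
For every $\theta\in[0,1]$, a one-species Hecke system has exactly one translation-invariant stationary measure $\mu_\theta$ whose density is almost surely $\theta$. The process converges to $\mu_\theta$ from every translation-invariant initial law with this density. The extremal stationary measures are the measures $\mu_\theta$ and the blocking measures $\mu_{(c)}$, $c\in\Z$.
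\end{theorem}

Product measures play two roles in the case of ASEP, and we have to replace both. First, they give a formula for the flux, which shows that it is strictly concave. We prove this property without a formula.

\begin{theorem}[Theorem \ref{thm:concave}]\label{intro:concave}
The flux $f(\theta)$ of every Hecke system is strictly concave on $[0,1]$.
\end{theorem}

Second, the fluctuations of a product measure push a shock around, so that it cannot be stationary. We know nothing about the fluctuations of $\mu_\theta$. We show instead that a stationary shock with nonzero current would make the current through a bond deterministic up to a bounded error. In one dimension this is impossible, because a shift of time costs almost no entropy.

Several ingredients come from earlier work. The coupling arguments of Section \ref{ssec:couplings} and the comparison of a stationary measure with its shift are due to Liggett \cite{Lig76}. Blocking measures were used to control the order of second class particles in ASEP by Bal\'azs-Sepp\"al\"ainen \cite{BS09}, and related estimates were used to compare initial conditions in \cite{QS23,ACH24}. The exact variational formula for $q=0$ is due to Sepp\"al\"ainen \cite{Sep99}. Our rate of convergence for the flux is in the spirit of Alexander \cite{Ale97}. The estimate for shifts of time is the one of Mountford \cite{Mou95} and Ram\'irez-Varadhan \cite{RV96}.

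The results closest to Theorem \ref{intro:concave} are the recent proofs that limit shapes have no corners. They are due to OpenAI \cite{OAI26} for planar first-passage percolation with Gamma weights, and to Janjigian-Rassoul-Agha-Sepp\"al\"ainen \cite{JRS26} for the corner growth model with general weights. Three steps of Section \ref{sec:concave} have counterparts in \cite{OAI26}: a change of measure in a strip, independent trials in parallel strips, and a count of cheap paths. Those proofs work with paths in a random metric, and one can expect them to adapt to $q=0$. For $q>0$ there is no such metric, and we work with barriers made of stationary solutions.

Section \ref{sec:prelim} collects definitions and coupling facts. In Section \ref{sec:var} we derive the variational formula and define the flux, and Section \ref{sec:concave} proves Theorem \ref{intro:concave}. Theorems \ref{intro:one} and \ref{intro:multi} are proved in Sections \ref{sec:one} and \ref{sec:multi}. Section \ref{sec:examples} specializes them to ASEP$(q,M)$ and to periodic rates. Three routine estimates are deferred to the Appendix.

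\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $C$ is a large constant that depends on the system and may change from line to line.

\subsection{Mallows measure and blocking measures}

A permutation $\omega$ of $\Z$ is \emph{balanced} if the sets $\{x\le0:\omega(x)>0\}$ and $\{x>0:\omega(x)\le0\}$ are finite and of equal size.

\begin{theorem}\cite[Theorem 3.3]{GO12}
There is a unique probability measure $\cM_0$ on balanced permutations that is $q$-exchangeable: for every finite interval $I$, given the values outside $I$, the relative order of the values on $I$ has the Mallows distribution.
\end{theorem}

For $q=0$ all Mallows measures are point masses at the identity. For $\omega\sim\cM_0$, the shifts $\cM_c$ are the laws of $\omega-c$, $c\in\Z$.

A configuration $\eta\in\{0,1\}^\Z$ is \emph{blocking} if it has finitely many holes at sites $x>0$ and finitely many particles at sites $x\le0$. Its \emph{charge} is the first number minus the second. The \emph{blocking measure} $\mu_{(c)}$ is the law of $(\mathbf 1_{\omega(x)>c})_{x\in\Z}$. It lives on blocking configurations of charge $c$. We write $\mu_{(+\infty)}$ and $\mu_{(-\infty)}$ for the point masses at the empty and the full configuration.

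\subsection{Hecke systems}

\begin{definition}
Let $I=\{a+1,\dots,b\}$, and let $\sigma$ be a Mallows permutation of $b-a$ letters. The shuffle of $I$ puts at the site $a+i$ the $\sigma(i)$-th smallest of the types that were in $I$.
\end{definition}

In the language of \cite{Buf20}, a shuffle is the multiplication by the Mallows element of a parabolic subalgebra of the Hecke algebra.

Each move of a Hecke system \emph{rings} at the times of an independent Poisson process. A ring carries independent Mallows permutations, one for each interval of the move. We call all these data the \emph{noise}. Unless stated otherwise, all processes are driven by the same noise, and initial data are independent of it. The \emph{support} of a move is the smallest interval that contains $\{a,\dots,b\}$ for each of its intervals. Let $\ell$ bound the sizes of the supports.

Given $(x,t)$, run time backwards from $J(t)=\{x\}$, and add to $J$ the support of every ring whose support meets it. The state at $(x,t)$ depends only on these rings and on the initial data in $J(0)$. The endpoints of $J$ make bounded jumps at a bounded rate. Hence there is $\kappa$ such that for all $K\ge0$
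\begin{equation}\label{eq:cone}
\PP\big(|y-x|>\kappa(t-s)+K\ \text{for some }s\le t,\ y\in J(s)\big)\le Ce^{-K/C}.
\end{equation}
This defines a Feller process on $[0,1]^\Z$. It commutes with non-decreasing maps of the types, and on $\{0,1\}^\Z$ it preserves the coordinatewise order. Every shuffle preserves a $q$-exchangeable law. Therefore the monotone images of $\cM_0$, among them the measures $\mu_{(c)}$, are stationary.

\subsection{Height functions}

A \emph{height function} of $\eta\in\{0,1\}^\Z$ is a function $h:\Z\to\Z$ with $h(x-1)-h(x)=\eta_x$. It is normalized by $h(0)=0$ unless another choice is made. A shuffle of $\{a+1,\dots,b\}$ changes $h(x)$ only for $a<x<b$. Thus $h(x,t)-h(x,0)$ is the net number of particles that have crossed from $x$ to $x+1$. We write $h(\cdot,t)=\Phi_{s,t}h(\cdot,s)$ and $\Phi_t=\Phi_{0,t}$, and call such a process a \emph{solution}. We say that $\eta$ has \emph{density} $\theta$ if $h(x)/x\to-\theta$ as $x\to\pm\infty$.

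For a stationary measure one has $\E[h(x,t)-h(x,0)]=jt$, where the \emph{current} $j$ does not depend on $x$. The current is the expectation of a local function.

A site where two configurations differ is a \emph{discrepancy}. After the same shuffle of $I=\{a+1,\dots,b\}$, any two configurations are ordered on $I$. This has two consequences. The number of discrepancies in $I$ does not increase. Also, the difference of two height functions becomes monotone on $[a,b]$, so it lies between its values at $a$ and $b$. Hence
\begin{equation}\label{eq:contract}
\Phi_th(x)-\Phi_th'(x)\le\max_{y\in J(0)}\big(h(y)-h'(y)\big),
\end{equation}
and in particular $\Phi_t$ preserves the order of height functions. Tracing a violation backwards in time through finitely many rings gives the following local version.

\begin{lemma}[Comparison principle]\label{lem:comparison}
Let $\Sigma$ be a strip or a half-plane in space-time with straight boundaries. Let $h,h'$ be solutions for two noises that agree on $\Sigma$, meaning that they have the same rings with supports meeting $\Sigma$. Suppose that $h\le h'$ in $\Sigma$ at time $0$, and within distance $\ell+1$ of the lateral boundary at all times $t\le S$. Then $h\le h'$ in $\Sigma$ up to time $S$.
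\end{lemma}

\subsection{Couplings}\label{ssec:couplings}

We use some standard facts on Feller processes on compact spaces, see \cite{Lig05}. Limit points of Ces\`aro averages in time are stationary. Every stationary measure is a mixture of extremal ones. A stationary measure is extremal if and only if the stationary process is ergodic, and then no other stationary measure is absolutely continuous with respect to it.

Starting the joint process from a coupling of stationary measures and taking a Ces\`aro limit, one gets a \emph{stationary coupling} with the same marginals. It inherits translation invariance and inequalities between the components. We write $\tau\nu$ for the law of $(\eta_{x+M})_{x\in\Z}$ when $\eta\sim\nu$.

\begin{lemma}\label{lem:ordered}
Under a stationary coupling $\bar\nu$ of two one-species processes, almost surely $\eta\le\eta'$ or $\eta\ge\eta'$ in each of the following cases:
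\begin{enumerate}
\item[(a)] $\bar\nu$ is translation-invariant;
\item[(b)] the number of discrepancies is almost surely finite;
\item[(c)] for both signs, all limit points of $\frac1n\sum_{k=1}^n\tau^{\pm k}\bar\nu$ are concentrated on $\{\eta=\eta'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a move $\mathsf m$, let $\Gamma_{\mathsf m}\ge0$ be the mean rate at which its rings reduce the number of discrepancies in its support. Let $p(x)$ be the probability of a discrepancy within distance $\ell$ of $x$. The mean number of discrepancies in $[x_1,x_2]$ is constant in time. So the sum of $\Gamma_{\mathsf m}$ over the moves supported in $[x_1,x_2]$ is at most $C(p(x_1)+p(x_2))$. In case (a) we divide by $x_2-x_1$. In cases (b) and (c) we have $\liminf_{x\to\pm\infty}p(x)=0$. Thus all $\Gamma_{\mathsf m}$ vanish, and almost surely no ring reduces the number of discrepancies.

Suppose that with positive probability $[-L,L]$ contains discrepancies of both signs. Take all moves that have an interval meeting $[-L,L]$. Join neighboring sites if they lie in a common interval of these moves, and let $\Lambda\supset[-L,L]$ be the resulting connected component. With positive probability these moves ring in turn many times, with identity permutations, and nothing else rings nearby. Every change then removes an inversion, so both configurations end up non-decreasing on $\Lambda$. They are then ordered on $\Lambda$, while no particle has entered or left it. So the number of discrepancies has dropped, a contradiction.
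\end{proof}

\section{Mallows measure and a variational formula}\label{sec:var}

\subsection{The order of second class particles}

We start with a form of G\"artner's transform \cite{Gar88}.

\begin{lemma}\label{lem:exp}
Let $q>0$ and $a\le x\le b$, and define $p\in[0,1]$ by $q^{-x}=pq^{-a}+(1-p)q^{-b}$. After a shuffle of $\{a+1,\dots,b\}$ one has
\[
\E\, q^{h(x)}=p\,q^{h(a)}+(1-p)\,q^{h(b)}.
\]
\end{lemma}

\begin{proof}
Let $a<x<b$ and condition on $h(x\pm1)$. If $\eta_x+\eta_{x+1}=1$, then $h(x)$ equals $h(x-1)$ with probability $1/(1+q)$, and $h(x+1)$ otherwise. In the other two cases $h(x)$ is determined. In all three cases the conditional mean of $q^{h(x)}$ is $(q^{h(x-1)}+q\cdot q^{h(x+1)})/(1+q)$. The solutions of the resulting recursion for $\E q^{h(x)}$ are the linear combinations of $1$ and $q^{-x}$.
\end{proof}

The next lemma says that $\Phi_t$ commutes with the minimum of two height functions up to a bounded error. The uniformity in $c$ will be needed in Section \ref{sec:one}.

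\begin{lemma}\label{lem:min}
Let $h^1,h^2$ be height functions of configurations $\eta^1\le\eta^2$. Put
\[
\Delta_c=\min\big(\Phi_th^1(x),\Phi_th^2(x)+c\big)-\Phi_t\big[\min(h^1,h^2+c)\big](x)\ \ge0 .
\]
For all $x$, $t$ and all integers $m\ge1$ one has $\PP\big(\sup_{c\in\Z}\Delta_c\ge m\big)\le 2q^m/(1-q)^2$.
\end{lemma}

\begin{proof}
For $q=0$ a shuffle replaces $h(x)$ by $\min(h(a),h(b)+b-x)$, so $\Delta_c=0$. Let $q>0$. We may delete all rings except the finitely many on which the state at $(x,t)$ depends.

Let $g$ be the solution started from $\min(h^1,h^2+c)$. Its configuration stays between $\eta^1$ and $\eta^2$. The function $k=h^1-h^2$ increases by one at each discrepancy of $(\eta^1,\eta^2)$ and is constant elsewhere. Therefore at every time $g-h^1=H\circ k$, where $H$ is a height function on the range of $k$. It records which discrepancies are occupied in $g$. Initially $H(k)=\min(0,c-k)$.

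Let $\mathcal G$ be generated by the times of the rings and by the states of $(\eta^1,\eta^2)$ after all shuffles. Consider a shuffle of $\{a+1,\dots,b\}$. The new state of $(\eta^1,\eta^2)$ reveals where $\sigma$ takes its low, middle and high values, and the middle values sit at the discrepancies. Permuting the middle values among their positions changes $\operatorname{inv}(\sigma)$ only through their own inversions. So, given $\mathcal G$, the relative orders of the middle values in different shuffles are independent and Mallows distributed. In other words, given $\mathcal G$, the function $H$ undergoes a deterministic sequence of shuffles, of the intervals $\{k(a)+1,\dots,k(b)\}$.

Initially $q^{H(k)}\le1+q^{c-k}$. By Lemma \ref{lem:exp}, this bound on $\E[q^{H(k)}\mid\mathcal G]$ survives every shuffle. Take $k=k(x,t)$, which is $\mathcal G$-measurable. Then $\Delta_c=\min(0,c-k)-H(k)$, and so
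\[
\E\big[q^{-\Delta_c}-1\mid\mathcal G\big]\le q^{|c-k|}.
\]
Markov's inequality and summation over $c$ give the bound $\frac{1+q}{1-q}\cdot\frac{q^m}{1-q^m}$.
\end{proof}

\subsection{The variational formula}

Let $V_y(x)=(y-x)^+$ be the height function of the step configuration at $y$, and set
\[
d(y,s;x,t)=\Phi_{s,t}V_y(x).
\]
This function is $1$-Lipschitz in $x$ and in $y$. Since $h\le h(y)+V_y$, every solution satisfies
\begin{equation}\label{eq:upper}
h(x,t)\le h(y,s)+d(y,s;x,t).
\end{equation}
An event holds \emph{with overwhelming probability} if it fails with probability $O(t^{-k})$ for every $k$, uniformly in the sites and in the initial data.

\begin{proposition}\label{prop:var}
For every height function $h$ and every $x$, with overwhelming probability
\[
\Phi_th(x)\ge\min_{|y-x|\le2\kappa t}\big(h(y)+d(y,0;x,t)\big)-\log^4t .
\]
\end{proposition}

\begin{proof}
For an interval $Y$ put $h_Y=\min_{y\in Y}(h(y)+V_y)$. This function equals $h$ on $Y$. Its configuration is full to the left of $Y$ and empty to the right of $Y$. For $Y=\{y:|y-x|\le2\kappa t\}$, the bound \eqref{eq:cone} gives $\Phi_th(x)=\Phi_th_Y(x)$ with overwhelming probability.

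If an interval $Y$ is cut into a left part $Y'$ and a right part $Y''$, then $h_Y=\min(h_{Y'},h_{Y''})$, and the configuration of $h_{Y'}$ lies below that of $h_{Y''}$. So Lemma \ref{lem:min} applies. Bisect repeatedly down to single points. There are $O(t)$ cuts on $O(\log t)$ levels, and with overwhelming probability no cut loses more than $\log^2t$.
\end{proof}

\subsection{The flux}

Let $F_\theta(x)=\lfloor-\theta x\rfloor$. By Lemma \ref{lem:A2} there is a number $f(\theta)$, the \emph{flux}, such that
\begin{equation}\label{eq:flux}
|\E\,\Phi_tF_\theta(0)-f(\theta)t|\le Ct^{3/5},\qquad t\ge1,\quad\theta\in[0,1].
\end{equation}
Put $e_t(y)=\E\, d(y,0;0,t)$.

\begin{proposition}\label{prop:flux}
The function $f$ is Lipschitz and concave, vanishes at $0$ and $1$, and is positive on $(0,1)$. Moreover:
\begin{enumerate}
\item[(a)] For $t\ge1$ one has $e_t(y)-\theta y\ge f(\theta)t-Ct^{3/5}$ for all $y$, and $e_t(y)-\theta y\le f(\theta)t+Ct^{3/5}$ for some $|y|\le2\kappa t$.
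\item[(b)] If the initial configuration almost surely has a density $\varrho$, possibly random, then $h(0,t)/t\to f(\varrho)$ in $L^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first inequality in (a) is the expectation of \eqref{eq:upper}. By Lemma \ref{lem:A1}, with overwhelming probability $\Phi_tF_\theta(0)$ and all $d(y,0;0,t)$ with $|y|\le2\kappa t$ are within $t^{3/5}$ of their means. So the second inequality follows from Proposition \ref{prop:var}. Thus $f$ is the uniform limit of the concave $2\kappa$-Lipschitz functions $t^{-1}\min_{|y|\le2\kappa t}(e_t(y)-\theta y)$. Part (b) follows by comparing $h$ with $F_\varrho$ in \eqref{eq:contract}, using \eqref{eq:cone}, \eqref{eq:flux} and Lemma \ref{lem:A1}. Clearly $f(0)=f(1)=0$.

Let $0<\theta<1$ and $q>0$. By Lemma \ref{lem:exp}, a shuffle acts on the function $x\mapsto\E q^{h(x)}$ by a Markov kernel that fixes $q^{-x}$. Hence $\E q^{\Phi_th(0)}=\E q^{h(X_t)}$ for a random walk $X$ started at $0$, whose jumps are the products of these kernels along the moves. By Jensen's inequality, each kernel does not increase $\chi(x)=(q^{-x})^\theta$, and decreases it strictly for $a<x<b$. Every $x$ is such a point for some move. By periodicity, the generator of $X$ maps $\chi$ to at most $-\chi/C$, with $C$ depending on $\theta$. Therefore $\E q^{\Phi_tF_\theta(0)}\le Ce^{-t/C}$, which gives $f(\theta)>0$.

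For $q=0$ a shuffle produces the highest function with given values at $a$ and $b$. So the flux is at least the one for $q=1/2$.
\end{proof}

Call $\theta\in[0,1]$ \emph{extreme} if it is not an interior point of an interval on which $f$ is affine.

\begin{proposition}\label{prop:exist}
Let $\theta$ be extreme. Start from a translation-invariant law with almost sure density $\theta$, for instance the Bernoulli measure. Then every Ces\`aro limit point is a translation-invariant stationary measure with almost sure density $\theta$ and current $f(\theta)$.
\end{proposition}

\begin{proof}
Under the limit point, the density $\varrho$ exists by the ergodic theorem. The mean number of particles per period is conserved, so $\E\varrho=\theta$. By Proposition \ref{prop:flux}(b) applied to the initial law, the current of the limit point is $f(\theta)$. By the same statement applied to the limit point, it is $\E f(\varrho)$. Equality in Jensen's inequality at an extreme point forces $\varrho=\theta$.
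\end{proof}

\section{Strict concavity of the flux}\label{sec:concave}

\begin{theorem}\label{thm:concave}
The function $f$ is strictly concave.
\end{theorem}

In this section we assume the contrary. Let $[\lambda,\rho]$, $\lambda<\rho$, be a maximal interval on which $f$ is affine, say $f(\theta)=\beta+v\theta$. We will choose a scale $R$ that measures the step solution along the line $x=vt$, and then prove that this solution is $o(R)$.

\subsection{The moving frame}

Set $\gamma=(\lambda+\rho)/2$ and $\alpha=(\rho-\lambda)/2$. For a solution $h$ and real $z,z'$ put
\begin{align*}
\hat h(z,t)&=h(\lfloor z+vt\rfloor,t)-\beta t+\gamma z,\\
D(z,s;z',t)&=d(\lfloor z+vs\rfloor,s;\lfloor z'+vt\rfloor,t)-\beta(t-s)+\gamma(z'-z).
\end{align*}
Then \eqref{eq:upper} becomes
\begin{equation}\label{eq:triangle}
\hat h(z',t)\le\hat h(z,s)+D(z,s;z',t).
\end{equation}
In particular, $D$ satisfies the triangle inequality. Changing a spatial argument of $\hat h$ or $D$ by $\delta$ changes the value by at most $2|\delta|+1$. By periodicity, $D(z,s;z+y,s+t)$ differs by at most $C$ from a copy of $D(0,0;y,t)$ that depends only on the noise during $[s,s+t]$. We use these two facts without further comment.

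The points $\lambda$ and $\rho$ are extreme. Let $h^\lambda$ and $h^\rho$ be stationary solutions with these densities, given by Proposition \ref{prop:exist}. Put $H^+=\hat h^\lambda$ and $H^-=\hat h^\rho$. Then $H^\pm(0,0)=0$ and
\begin{equation}\label{eq:mean}
\E H^\pm(z,t)=\pm\alpha z+O(1).
\end{equation}
By stationarity, for every $\delta>0$
\begin{equation}\label{eq:flat}
\text{the variables }\ \sup_{z\in\R}\big(|H^\pm(z,t)-H^\pm(0,t)\mp\alpha z|-\delta|z|\big),\ t\ge0,\ \text{ are tight.}
\end{equation}

Write $D_t=D(0,0;0,t)$, and let
\[
r(t)=1+\sup_{s\le t}\|D_s^+\|_{100},
\]
where $\|\cdot\|_p$ is the $L^p$ norm and $D_s^+=\max(D_s,0)$.

\begin{lemma}\label{lem:rupper}
One has $r(t)\le Ct^{3/5}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Take $y$ from the second inequality of Proposition \ref{prop:flux}(a) with $\theta=\gamma$. Together with the first inequality for $\theta\in\{\lambda,\rho\}$ this gives
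\[
\beta t+\theta(y+vt)-Ct^{3/5}\le e_t(y)\le\beta t+\gamma(y+vt)+Ct^{3/5}.
\]
Hence $|y+vt|\le Ct^{3/5}$, and so $\E D_t\le Ct^{3/5}$. Now apply Lemma \ref{lem:A1}.
\end{proof}

Let $\Psi(u)=\max(u^{1/20},u^{3/4})$, and note that $\Psi(uu')\le\Psi(u)\Psi(u')$. A sequence of pairs $(T,R)$ with $T\to\infty$ is a \emph{scale} if
\begin{equation}\label{eq:scale}
r(uT)\le C\,\Psi(u)R\qquad\text{for all }u\ge1/T.
\end{equation}
Taking $u=1/T$ shows that $R\ge T^{1/20}/C$. In particular, the error in Proposition \ref{prop:var} is $o(R)$. We write $O_P(R)$ and $o_P(R)$ for random variables whose ratio to $R$ is tight or, respectively, tends to zero in probability.

\begin{lemma}\label{lem:time}
Let $(T,R)$ be a scale, fix $u>0$, and put $S=uT$. Uniformly in $z\in\R$,
\[
\E\sup_{t\le S}|H^\pm(z,t)-H^\pm(z,0)|\le C_uR.
\]
\end{lemma}

\begin{proof}
Let $H$ be either of $H^\pm$, and let $\Xi=\sup_{s\le t\le S}(H(z,t)-H(z,s))$. Split $[s,t]$ into dyadic intervals, at most two of each length $2^k\ge1$, and at most two pieces lying inside unit intervals. On a dyadic interval we use \eqref{eq:triangle}. On a unit interval, the oscillation of $H(z,\cdot)$ is at most $C$ times one plus the number of rings in a bounded box. Therefore, by \eqref{eq:scale},
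\[
\|\Xi\|_{100}\le C\sum_{1\le2^k\le S}(S/2^k)^{1/100}\,r(2^k)+CS^{1/100}\le C_uR .
\]
Put $Z=H(z,S)-H(z,0)$. Then $Z\le\Xi$ and $\E Z=O(1)$, so $\E|Z|\le C_uR$. It remains to note that $Z-\Xi\le H(z,t)-H(z,0)\le\Xi$ for all $t\le S$.
\end{proof}

\subsection{Barriers}

For $W,S>0$ let $\Sigma=\{(x,t):|x-vt|\le W,\ 0\le t\le S\}$. For a noise $\cN$, let $G(\cN)$ be the event that the solutions driven by $\cN$ satisfy
\[
|H^\pm(z,t)\mp\alpha z|\le\alpha W/5\qquad\text{for both signs, all }z\in\{-W,0,W\},\text{ and all }t\le S.
\]
In the setting of Lemma \ref{lem:time}, with $W\ge R$, that lemma and \eqref{eq:flat} give
\begin{equation}\label{eq:G}
\PP(G(\cN)^c)\le C_uR/W+o(1).
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $\cN$ and $\cN'$ be coupled noises, where the rates of $\cN$ may be multiplied by a constant from $[1,2]$. Let $D$ and $D'$ be the corresponding functions. Let $W$ be large, and fix $|z|\le\alpha W/10$. With overwhelming probability, if $G(\cN)$ and $G(\cN')$ occur and the noises agree on $\Sigma$, then
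\[
D'(0,0;z,S)\ge\min\big(D(0,0;z,S),\ \alpha W/2\big)-C\log^4S .
\]
\end{lemma}

\begin{proof}
Put $c=\lceil\alpha W\rceil$. Let $g$ be the solution for $\cN$ started from the minimum of $V_0$, $h^\lambda(\cdot,0)+c$ and $h^\rho(\cdot,0)+c$. For all $t\le S$,
\[
\hat g(W,t)\le H^-(W,t)+c\le\alpha W/5+1 .
\]
On the other hand, \eqref{eq:triangle} for $H^+$ and the noise $\cN'$ gives $D'(0,0;W,t)\ge4\alpha W/5$. The same two bounds hold at $-W$, with the roles of $H^+$ and $H^-$ exchanged. Also $g\le V_0$ at time $0$. By Lemma \ref{lem:comparison}, $\hat g(z,S)\le D'(0,0;z,S)$.

By Proposition \ref{prop:var} and \eqref{eq:upper}, with overwhelming probability
\[
\hat g(z,S)\ge\min\big(D(0,0;z,S),\ H^+(z,S)+c,\ H^-(z,S)+c\big)-C\log^4S .
\]
On $G(\cN)$ we have $H^\pm(z,S)+c\ge-\alpha W/5-2|z|-1+\alpha W\ge\alpha W/2$.
\end{proof}

\begin{lemma}\label{lem:peaks}
There is a scale with $R=r(T)$.
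\end{lemma}

\begin{proof}
We first show that $r(t)t^{-1/10}$ is unbounded on $[1,\infty)$. Otherwise $(T,T^{1/10})$ is a scale. Take $S=T$, $W=T^{1/4}$ and $\eps=T^{-4/5}$. Let $\cN'$ be the usual noise, and let $\cN$ have all rates multiplied by $1+\eps$. The mean number of rings that meet $\Sigma$ is $O(TW)$, and $\eps^2TW\to0$. So the two noises can be coupled to agree on $\Sigma$ with probability $1-o(1)$.

Multiplying the rates amounts to a change of time. Hence the stationary solutions for $\cN$ have the joint law of
\[
H^\pm\big(z-\eps vt,(1+\eps)t\big)+\eps t(\beta+\gamma v).
\]
Since $\eps T=T^{1/5}=o(W)$, Lemma \ref{lem:time} and \eqref{eq:flat} show that both $G(\cN)$ and $G(\cN')$ have probability $1-o(1)$. They also show that at $z=0$, $t=T$ the two expressions above equal
\[
f(\lambda)T^{1/5}+o_P(T^{1/5})\qquad\text{and}\qquad f(\rho)T^{1/5}+o_P(T^{1/5}).
\]
As $f(\gamma)>0$, one of $f(\lambda),f(\rho)$ is positive. By \eqref{eq:triangle} and Lemma \ref{lem:barrier}, $D'(0,0;0,T)\ge T^{1/5}/C$ with probability $1-o(1)$. This contradicts $r(T)\le CT^{1/10}$.

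Now let $n\ge1$. By Lemma \ref{lem:rupper}, the function $r(t)/\Psi(t/n)$ is bounded on $[1,\infty)$. Choose $T\ge1$ at which it is at least half of its supremum. Then for $uT\ge1$
\[
r(uT)\le2r(T)\,\Psi(uT/n)/\Psi(T/n)\le2\Psi(u)\,r(T).
\]
Moreover, $r(T)T^{-1/20}\ge\frac12\sup_{1\le t\le n}r(t)t^{-1/20}$, and the right-hand side tends to infinity with $n$. So $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:concave}}

From now on $(T,R)$ is the scale of Lemma \ref{lem:peaks}. In the next two lemmas $u>0$ is fixed, $S=uT$, and constants may depend on $u$.

\begin{lemma}\label{lem:lower}
For every fixed $K$, uniformly in $s\ge0$,
\[
\inf_{|z|,|z'|\le KR}\big(D(z,s;z',s+S)-\alpha|z'-z|\big)\ge-o_P(R).
\]
\end{lemma}

\begin{proof}
By passing to a finite net, it suffices to show that for fixed $y\in\R$ and $\eps>0$ the probability of
\begin{equation}\label{eq:fast}
D(0,0;yR,S)\le(\alpha|y|-\eps)R
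\end{equation}
tends to zero. Let $y\ge0$; for $y<0$ one uses $H^-$ in place of $H^+$. Suppose the claim fails. After decreasing $\eps$, the probability is at least $\eps$ along a subsequence.

Fix a large $n$, then a much larger $L$, and put $W=LR$. Choose $z_1,\dots,z_n\in M\Z$ of size $O(R)$ at mutual distances at least $3W$. Let the noise $\cN_i$ agree with the given noise $\cN$ on the translate of $\Sigma$ by $z_i$, and use a fresh independent copy elsewhere. The noises $\cN_i$ are independent. So with probability at least $1-(1-\eps)^n$ there is an $i$ for which the translate of \eqref{eq:fast} by $z_i$ holds for $\cN_i$.

Apply Lemma \ref{lem:barrier} and \eqref{eq:G} to each of the $n$ translates, with $\cN'=\cN_i$. Outside an event of probability
\[
\delta=(1-\eps)^n+Cn/L+o(1)
\]
we obtain $D(z_i,0;z_i+yR,S)\le(\alpha y-\eps/2)R$ for some $i$, now for the noise $\cN$. By \eqref{eq:triangle} and \eqref{eq:flat} this implies $H^+(0,S)\le-\eps R/3$, up to a further event of probability $o(1)$. But $H^+(0,S)\le D_S$, and $\|D_S^+\|_{100}\le CR$. Hence
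\[
\E H^+(0,S)\le-(1-\delta)\eps R/3+C\delta^{1/2}R .
\]
For small $\delta$ this contradicts \eqref{eq:mean}.
\end{proof}

\begin{lemma}\label{lem:small}
One has $\E D_S^+=o(R)$.
\end{lemma}

\begin{proof}
Since $\|D_S^+\|_{100}\le CR$, it is enough to prove that $D_S^+=o_P(R)$. Suppose that $\PP(D_S\ge\eps R)\ge\eps$ along a subsequence. Fix a large integer $m$, and put $n=m^8$ and $t_i=iS$. By \eqref{eq:scale} and Markov's inequality, with probability at least $3/4$
\begin{equation}\label{eq:cheap}
D_{nS}\le Cm^6R,
\end{equation}
where $C$ does not depend on $m$. We work on this event and let $T\to\infty$ with $m$ fixed.

Apply Proposition \ref{prop:var} on each interval $[t_{i-1},t_i]$, at all sites $|x|\le CnS$. With overwhelming probability there are points $z_0=0,z_1,\dots,z_n=0$ such that
\[
D_{nS}\ge\sum_{i=1}^nA_i-o(R),\qquad A_i=D(z_{i-1},t_{i-1};z_i,t_i).
\]
Use \eqref{eq:triangle} for $H^\pm$ up to time $t_i$ and for $H^\mp$ after it. This gives
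\[
\sum_{k=1}^nA_k\ge H^\pm(z_i,t_i)-H^\mp(z_i,t_i)+H^\mp(0,t_n).
\]
For the better sign the right-hand side is at least $\alpha|z_i|-O_P(R)$, by \eqref{eq:flat} and Lemma \ref{lem:time}. Thus $\max_i|z_i|=O_P(R)$, and Lemma \ref{lem:lower} yields
\begin{equation}\label{eq:steps}
A_i\ge\alpha|z_i-z_{i-1}|-o_P(R),\qquad 1\le i\le n.
\end{equation}
Together with \eqref{eq:cheap} this shows that $\max_i|z_i|\le nR$ with probability at least $2/3$, if $m$ is large.

Let $\delta=\eps/40$. For a grid point $z\in\delta R\,\Z$, call an index $i$ \emph{slow} if $D(z,t_{i-1};z,t_i)\ge\eps R-C$. For each $z$, the indices are slow independently, with probability at least $\eps$. Divide $\{1,\dots,n\}$ into $m^7$ blocks of $m$ consecutive indices. With probability at least $1-Cn^2\delta^{-1}(1-\eps)^m$, every block contains a slow index for every grid point $|z|\le2nR$.

Consider one block. If the sum of $|z_i-z_{i-1}|$ over it is at least $\delta R$, then by \eqref{eq:steps} the block contributes at least $\alpha\delta R-o_P(R)$ to $\sum A_i$. Otherwise all points $z_{i-1},z_i$ of the block are within $2\delta R$ of one grid point. For a slow index we then have $A_i\ge\eps R-8\delta R-C\ge\eps R/2$, and the other terms are at least $-o_P(R)$. In both cases the block contributes at least $\alpha\delta R-o_P(R)$. Hence $D_{nS}\ge\alpha\delta m^7R/2$ and \eqref{eq:cheap} hold together with positive probability. This is impossible for large $m$.
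\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concave}]
Choose $s\le T$ with $\|D_s^+\|_{100}\ge R/2$. Fix a large $n$, and cut $[0,s]$ into at most $n$ intervals of length $T/n$ and one shorter interval. By the triangle inequality, $D_s^+$ is at most a sum of independent nonnegative variables, one for each interval. By \eqref{eq:scale}, each of them has $L^{100}$ norm at most $Cn^{-1/20}R$ when $T$ is large. By Lemma \ref{lem:small}, all but the last have mean $o(R)$. For independent $X_i\ge0$, Rosenthal's inequality reads
\[
\Big\|\sum X_i\Big\|_p\le C_p\Big(\sum\E X_i+\big(\sum\E X_i^p\big)^{1/p}\Big).
\]
It gives $R/2\le Cn^{1/100-1/20}R+o(R)$, with $C$ independent of $n$. This is false for large $n$.
\end{proof}

\section{One-species stationary measures}\label{sec:one}

\subsection{Translation-invariant measures}

\begin{proposition}\label{prop:ti}
For every $\theta\in[0,1]$ there is a unique translation-invariant stationary measure $\mu_\theta$ with almost sure density $\theta$. Its current is $f(\theta)$, and it is stochastically increasing in $\theta$. Every translation-invariant stationary measure is a mixture of the measures $\mu_\theta$. From any translation-invariant initial law with almost sure density $\theta$, the process converges to $\mu_\theta$.
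\end{proposition}

\begin{proof}
By Theorem \ref{thm:concave} every $\theta$ is extreme, so Proposition \ref{prop:exist} gives existence and the value of the current.

Consider a translation-invariant stationary coupling of two measures with densities $\theta\le\theta'$. It is ordered by Lemma \ref{lem:ordered}(a). By the ergodic theorem, discrepancies have positive density whenever they are present. Hence $\eta\le\eta'$, with equality if $\theta=\theta'$. This proves uniqueness and monotonicity. The density is conserved, so conditioning on it preserves stationarity, which gives the decomposition.

For the last claim, run the process together with an independent initial sample of $\mu_\theta$. The mean number of discrepancies per period does not increase. By Proposition \ref{prop:exist} and the previous paragraph it vanishes in a Ces\`aro limit. So it tends to zero.
\end{proof}

\subsection{Absence of stationary shocks}

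In this subsection $\lambda<\rho$ are two densities with $f(\lambda)=f(\rho)$. Split the noise into two independent parts: $\cN_-$ consists of the rings whose support meets $\{x\le0\}$, and $\cN_+$ of the others. Let $(\cN_-',\cN_+')$ be an independent copy. We first show that at the density $\lambda$ the current is governed by the left part of the noise.

\begin{lemma}\label{lem:upstream}
Let $h$ and $h'$ start from the same sample of $\mu_\lambda$ and be driven by $(\cN_-,\cN_+)$ and $(\cN_-,\cN_+')$. Then the variables $h(0,t)-h'(0,t)$, $t\ge0$, are tight. The same holds for $\mu_\rho$ and two noises that share $\cN_+$.
\end{lemma}

\begin{proof}
Fix $\theta\in(\lambda,\rho)$. By strict concavity, $f(\theta)>f(\lambda)$. Let $h^\theta$ be driven by the same noise as $h$, and start it from a sample of $\mu_\theta$ that dominates the initial configuration of $h$. Fix $t$ and put
\[
c=\min_{s\le t}\big(h'(0,s)-h^\theta(0,s)\big)-\ell-1 .
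\]
Let $g$ be the solution for the noise of $h$ started from $\min(h,h^\theta+c)(\cdot,0)$. Then $g\le h'$ at time $0$. Up to time $t$ we also have $g\le h^\theta+c\le h'$ within distance $\ell+1$ of the origin. Lemma \ref{lem:comparison} is a pathwise statement, so it applies although $c$ is random. It gives
\begin{equation}\label{eq:gbelow}
g(x,t)\le h'(x,t),\qquad x\le0 .
\end{equation}

By the definition of $c$,
\[
h'(0,t)-h^\theta(0,t)-c=\ell+1+\max_{s\le t}\Big(\big[h'(0,t)-h'(0,s)\big]-\big[h^\theta(0,t)-h^\theta(0,s)\big]\Big).
\]
Each bracket is an increment of a stationary process. By the ergodic theorem, applied backwards in time, and by Proposition \ref{prop:flux}(b), the two brackets grow almost surely like $f(\lambda)(t-s)$ and $f(\theta)(t-s)$. Since $f(\lambda)<f(\theta)$, the left-hand side is tight in $t$.

Let $\eps>0$, and choose $m$ with $2q^m/(1-q)^2\le\eps$. At time $t$ the configurations of $h^\theta$ and $h'$ have laws $\mu_\theta$ and $\mu_\lambda$, and $\theta>\lambda$. So there is $L$, independent of $t$, such that with probability at least $1-\eps$
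\begin{equation}\label{eq:gap}
h^\theta(-L,t)+c\ge h'(-L,t)+m .
\end{equation}
Lemma \ref{lem:min} holds for all $c$ simultaneously. Together with \eqref{eq:gbelow} it shows that with probability at least $1-\eps$
\[
h'(-L,t)>\min\big(h(-L,t),\,h^\theta(-L,t)+c\big)-m .
\]
Under \eqref{eq:gap} the minimum must be attained by the first term. Hence $h'(0,t)\ge h(0,t)-m-L$ with probability at least $1-2\eps$. Exchanging $h$ and $h'$ proves the first claim.

For the second claim, take $h^\theta$ whose configuration lies below that of $h$, compare on the half-line $x\ge\ell$, and evaluate at a site far to the right. The argument is otherwise the same, because $f(\theta)>f(\rho)$ and $\theta<\rho$.
\end{proof}

\begin{proposition}\label{prop:noshock}
Suppose that $f(\lambda)=f(\rho)>0$. Let $h^\lambda$ and $h^\rho$ start from any coupling of $\mu_\lambda$ and $\mu_\rho$. Then the variables $h^\lambda(0,t)-h^\rho(0,t)$, $t\ge0$, are not tight.
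\end{proposition}

\begin{proof}
Suppose that they are. Keep the initial data fixed, and write $X_t$ and $Y_t$ for $h^\lambda(0,t)$ and $h^\rho(0,t)$ as functions of the noise. Write $\approx$ if the difference is tight in $t$. Using Lemma \ref{lem:upstream} and the assumption alternately, we get
\[
X_t(\cN_-,\cN_+)\approx X_t(\cN_-,\cN_+')\approx Y_t(\cN_-,\cN_+')\approx Y_t(\cN_-',\cN_+')\approx X_t(\cN_-',\cN_+').
\]
Denote the two ends of this chain by $X_t$ and $X_t'$. They are conditionally independent given the initial data. Choose $K$ with $\PP(|X_t-X_t'|>K)\le1/4$ for all $t$.

Fix $s>0$. By Lemma \ref{lem:A3}, the conditional laws of $X'_t$ and $X'_{t+s}$ merge in total variation as $t\to\infty$. So $\PP(|X_t-X'_{t+s}|>K)\le1/4+o(1)$, and therefore
\[
\PP\big(|X'_{t+s}-X'_t|\le2K\big)\ge1/2-o(1).
\]
By stationarity $X'_{t+s}-X'_t$ has the law of $X_s$. Since $X_s/s\to f(\lambda)>0$ in probability, this is impossible for large $s$.
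\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:one}
The extremal stationary measures of a one-species Hecke system are exactly the measures $\mu_\theta$, $\theta\in[0,1]$, and $\mu_{(c)}$, $c\in\Z$.
\end{theorem}

\begin{proof}
The listed measures are stationary and live on pairwise disjoint sets. So it suffices to show that every extremal measure $\nu$ is in the list. If $\tau\nu=\nu$, this follows from Proposition \ref{prop:ti}. Assume that $\tau\nu\ne\nu$, and let $j$ be the current of $\nu$.

\smallskip
\emph{Step 1: $\nu$ and $\tau\nu$ are stochastically ordered.} Start two solutions from $h$ and $h(\cdot+M)$, where the configuration of $h$ has law $\nu$. Their difference takes values in $[0,M]$ at time $0$, and hence at all times. A Ces\`aro limit is a stationary coupling of $\nu$ and $\tau\nu$ with $|\sum_{x\in I}(\eta_x-\eta'_x)|\le M$ for all intervals $I$.

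Limit points of its spatial averages are translation-invariant and satisfy the same bound. By Lemma \ref{lem:ordered}(a) they are ordered, so they have at most $M$ discrepancies, and hence none. By Lemma \ref{lem:ordered}(c) the coupling itself is ordered. The events $\{\eta\le\eta'\}$ and $\{\eta\ge\eta'\}$ are preserved by the dynamics. Conditioning on one of them gives a stationary coupling, and its marginals are still $\nu$ and $\tau\nu$ by extremality.

\smallskip
\emph{Step 2: the limits at infinity.} By Step 1, $\tau^n\nu$ is monotone in $n$. As $n\to\pm\infty$ it converges to two different translation-invariant stationary measures $\nu_\pm$, both with current $j$.

Let $\bar\eta=(\eta_1+\dots+\eta_M)/M$. Under $\tau^n\nu$ the long time average of $\bar\eta$ is deterministic, by extremality. In a monotone coupling, its $L^1$ distance to the long time average under $\nu_\pm$ is $|\tau^n\nu(\bar\eta)-\nu_\pm(\bar\eta)|$, which tends to zero. So the latter average is deterministic too. Its conditional mean given the density equals the density. By Proposition \ref{prop:ti}, $\nu_-=\mu_\lambda$ and $\nu_+=\mu_\rho$ for some $\lambda\ne\rho$ with $f(\lambda)=f(\rho)=j$.

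In a monotone coupling of $\nu$ and $\nu_\pm$, the probability of a discrepancy at $x$ tends to zero as $x\to\pm\infty$. Therefore under $\nu$
\begin{equation}\label{eq:ends}
\E\max_{0\le x\le n}|h(x)+\rho x|=o(n),\qquad\E\max_{-n\le x\le0}|h(x)+\lambda x|=o(n).
\end{equation}
Suppose that $\lambda>\rho$, and take $\theta\in(\rho,\lambda)$. Then \eqref{eq:ends} gives $\E\max_{|x|\le n}(F_\theta(x)-h(x))=o(n)$. By \eqref{eq:contract} this implies $j\ge f(\theta)$, against strict concavity. Thus $\lambda<\rho$, and $\tau^n\nu$ increases with $n$.

\smallskip
\emph{Step 3: $\nu$ is a shock of finite width.} For configurations $\eta^-\le\eta\le\eta^+$ put
\[
A(x)=\sum_{y\le x}(\eta_y-\eta^-_y),\qquad B(x)=\sum_{y>x}(\eta^+_y-\eta_y).
\]
Take a stationary coupling $\eta^-\le\eta\le\eta^+$ of $\tau^{-n}\nu$, $\nu$ and $\tau^n\nu$. The mean number of discrepancies of $(\eta^-,\eta^+)$ is a telescoping sum and is at most $2nM$. We claim that
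\begin{equation}\label{eq:width}
\PP\big(\min(A(x),B(x))\ge m\big)\le2q^m/(1-q)^2,\qquad x\in\Z,\quad m\ge1 .
\end{equation}

Add a fourth configuration $\zeta$. At time $0$ it equals $\eta^-$ to the left of some point and $\eta^+$ to the right of it, and the point is chosen so that $\sum_y(\zeta_y-\eta_y)=0$. Normalize the height functions so that those of $\eta^-$ and $\zeta$ agree near $-\infty$, and those of $\eta^+$ and $\zeta$ agree near $+\infty$. Initially the height function of $\zeta$ is the minimum of the other two. At later times they exceed it by $A(x)$ and $B(x)$, computed for $\zeta$ in place of $\eta$. So Lemma \ref{lem:min} gives \eqref{eq:width} for $\zeta$ at all times.

Now take a Ces\`aro limit of the four processes. The event in \eqref{eq:width} is open, so the bound persists. The identity $\sum_y(\zeta_y-\eta_y)=0$ persists too, because the finite set of discrepancies of $(\eta^-,\eta^+)$ has a stationary law. By Lemma \ref{lem:ordered}(b), $\zeta=\eta$ in the limit. This proves \eqref{eq:width}.

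Let $n\to\infty$ along a subsequence. We get a stationary coupling $\eta^-\le\eta\le\eta^+$ of $\mu_\lambda$, $\nu$ and $\mu_\rho$ that satisfies \eqref{eq:width}. By \eqref{eq:ends}, $B(x)\to\infty$ in probability as $x\to-\infty$. If $A(0)$ is infinite, then so are all $A(x)$. Hence \eqref{eq:width} implies that $A(0)<\infty$ almost surely. In the same way $B(0)<\infty$.

\smallskip
\emph{Step 4: conclusion.} In the last coupling, the net flows of $\eta^-$ and $\eta$ across the origin during $[0,t]$ differ by the change of $A(0)$. Those of $\eta$ and $\eta^+$ differ by the change of $B(0)$. As $A(0)$ and $B(0)$ are finite and stationary, $h^\lambda(0,t)-h^\rho(0,t)$ is tight. Proposition \ref{prop:noshock} forces $j=0$, that is, $\lambda=0$ and $\rho=1$.

Then $\eta^-$ is empty and $\eta^+$ is full, so $\nu$ lives on blocking configurations. The charge is conserved, so it equals a constant $c$ by extremality. A stationary coupling of $\nu$ and $\mu_{(c)}$ is ordered by Lemma \ref{lem:ordered}(b). Ordered configurations of equal charge coincide. Thus $\nu=\mu_{(c)}$.
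\end{proof}

\section{Multi-species stationary measures}\label{sec:multi}

For $w\in[0,1]^\Z$ and $a\in[0,1]$, let $\pi_aw=(\mathbf 1_{w_x>a})_{x\in\Z}$. These projections commute with the dynamics.

\begin{lemma}\label{lem:determined}
Let $\nu,\nu'$ be stationary measures on $[0,1]^\Z$. If for every $a$ the measures $\pi_a\nu$ and $\pi_a\nu'$ are equal and extremal, then $\nu=\nu'$.
\end{lemma}

\begin{proof}
We first show that $\eta=\eta'$ in any stationary coupling of an extremal one-species measure with itself. The coupling is ordered. For $\mu_{(c)}$ this is Lemma \ref{lem:ordered}(b). For $\mu_\theta$ it is Lemma \ref{lem:ordered}(c), whose assumption was verified in the proof of Proposition \ref{prop:ti}. Conditioning on $\{\eta\le\eta'\}$ or on $\{\eta\ge\eta'\}$ does not change the marginals, by extremality. Ordered configurations with the same law are equal.

Now take a stationary coupling $(w,w')$ of $\nu$ and $\nu'$. Almost surely $\pi_aw=\pi_aw'$ for all rational $a$, so $w=w'$.
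\end{proof}

Start the process from independent uniform types, and let $\cU$ be a Ces\`aro limit point. A similar measure for exclusion processes was constructed in \cite{BSS22}. The average of the one-site marginals over a period is uniform at all times, and hence under $\cU$. In particular, each $\pi_a$ is continuous $\cU$-almost everywhere. By Proposition \ref{prop:ti},
\[
\pi_a\,\cU=\mu_{1-a},\qquad a\in[0,1].
\]

\begin{theorem}\label{thm:multi}
The extremal stationary measures on $[0,1]^\Z$ are exactly the images of $\cU$ under non-decreasing maps $\phi:[0,1]\to[0,1]$, and the images of $\cM_0$ under non-decreasing maps $\psi:\Z\to[0,1]$.
\end{theorem}

\begin{proof}
Each such image is stationary, and its projections are extremal by Theorem \ref{thm:one}. If it is a convex combination of two stationary measures, then these have the same projections as the image. They coincide with it by Lemma \ref{lem:determined}. So the image is extremal.

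Conversely, let $\nu$ be extremal. A factor of an ergodic process is ergodic, so every $\pi_a\nu$ is extremal. The projections are ordered, and a blocking measure is not comparable with $\mu_\theta$ for $0<\theta<1$. By Theorem \ref{thm:one} there are two cases. Either $\pi_a\nu=\mu_{\theta(a)}$ for all $a$, or $\pi_a\nu=\mu_{(c(a))}$ for all $a$, with $c(a)\in\Z\cup\{\pm\infty\}$.

Since $\pi_{a'}w\uparrow\pi_aw$ as $a'\downarrow a$, the functions $1-\theta(a)$ and $c(a)$ are non-decreasing and right-continuous. Their values at $a=1$ are $1$ and $+\infty$. In the respective cases put
\[
\phi(u)=\min\{a:1-\theta(a)\ge u\},\qquad\psi(k)=\min\{a:c(a)\ge k\}.
\]
Then $\phi(u)>a$ if and only if $u>1-\theta(a)$, and $\psi(k)>a$ if and only if $k>c(a)$. So the image of $\cU$ under $\phi$, or of $\cM_0$ under $\psi$, has the same projections as $\nu$. Lemma \ref{lem:determined} completes the proof.
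\end{proof}

\begin{corollary}\label{cor:perm}
For any Hecke system, the stationary measures concentrated on permutations of $\Z$ are exactly the mixtures of the measures $\cM_c$, $c\in\Z$.
\end{corollary}

\begin{proof}
Embed $\Z$ increasingly in $[0,1]$. Almost all extremal components of such a measure live on permutations. Under a translation-invariant law, a given value that occurs almost surely occurs infinitely often, which excludes the images of $\cU$. The sequence $\psi(\omega(x))$ is a permutation only if $\psi$ is an increasing bijection of $\Z$, that is, a shift.
\end{proof}

\section{Interpretation in terms of particle processes}\label{sec:examples}

\subsection{ASEP with periodic bond rates}

Let $c_x>0$ be a periodic sequence. Shuffle the pair $\{x,x+1\}$ at rate $(1+q)c_x$. Then the two particles are put in increasing order at rate $c_x$ and in decreasing order at rate $qc_x$. So Theorems \ref{intro:multi}--\ref{intro:concave} apply to the multi-species ASEP with periodic bond rates. For constant rates $\mu_\theta$ is the Bernoulli measure, and Theorem \ref{thm:one} is the theorem of Liggett.

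\subsection{ASEP$(q,M)$}

Following \cite{Buf20}, divide $\Z$ into blocks $B_x=\{xM+1,\dots,xM+M\}$. Perform the move
\[
\big(B_x,\ B_{x+1},\ \{xM+M,\,xM+M+1\},\ B_x,\ B_{x+1}\big)
\]
at rate $1+q$, and record only the contents of the blocks. The result is the multi-species ASEP$(q,M)$. With one species, let $B_x$ and $B_{x+1}$ contain $n_1$ and $n_2$ particles. A particle jumps between them to the right and to the left at the rates
\[
\frac{(1-q^{n_1})(1-q^{M-n_2})}{(1-q^M)^2}\qquad\text{and}\qquad\frac{q\,(q^{n_1}-q^M)(q^{M-n_2}-q^M)}{(1-q^M)^2}.
\]

A stationary measure of ASEP$(q,M)$ lifts to a stationary measure of this Hecke system: one shuffles all blocks independently. Conversely, stationary measures project to stationary measures, and extremal ones to extremal ones. We arrive at the following statement.

\begin{corollary}
Let $q\in[0,1)$ and $M\ge1$. The extremal stationary measures of the one-species ASEP$(q,M)$ consist of one translation-invariant measure for each density in $[0,M]$ and one blocking measure for each integer. The current is a strictly concave function of the density. With any number of species, the extremal stationary measures are the projections to blocks of the measures from Theorem \ref{thm:multi}.
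\end{corollary}

\begin{remark}
We do not obtain formulas for $f$ or $\cU$, and we do not prove that $f$ is differentiable. Our arguments use continuous time and the monotonicity of height functions. In particular, they do not cover the stochastic six-vertex model.
\end{remark}

\appendix

\section{Proofs of some estimates}

\begin{lemma}\label{lem:A1}
For every $p\ge2$, uniformly in the height function $h$ and the site $x$,
\[
\|\Phi_th(x)-\E\,\Phi_th(x)\|_p\le C_p(t+1)^{11/20}.
\]
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $\lceil t\rceil$ intervals of length at most one. Let $Z=\Phi_th(x)$, and let $Z_i$ be its value after the noise in the $i$-th interval is resampled. Let $n_y$ count the rings in the two versions of this interval whose support contains $y$. A ring changes a height by at most $\ell$. So \eqref{eq:contract} gives $|Z-Z_i|\le\ell\max_{y\in J}n_y$, where $J$ is the domain of dependence at the end of the interval.

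The $n_y$ are Poisson variables with bounded means, independent of $J$. By \eqref{eq:cone}, $\|Z-Z_i\|_p\le C_p\log(t+2)$. The increments of the martingale that reveals the intervals in order are conditional expectations of $Z-Z_i$. Burkholder's inequality gives the bound $C_p(t+1)^{1/2}\log(t+2)$.
\end{proof}

\begin{lemma}\label{lem:A2}
There is a number $f(\theta)$ for which \eqref{eq:flux} holds.
\end{lemma}

\begin{proof}
Let $a(t)=\E\,\Phi_tF_\theta(0)$. By periodicity, $\E\,\Phi_sF_\theta(y)=F_\theta(y)+a(s)+O(1)$ for all $y$. Apply \eqref{eq:contract} on $[s,s+t]$ to $\Phi_sF_\theta$ and $F_\theta$, in both orders. The domain of dependence $J$ of $(0,s+t)$ at time $s$ is independent of $\Phi_s$. By Lemma \ref{lem:A1} with $p=20$,
\[
|a(s+t)-a(s)-a(t)|\le\E\max_{y\in J}|\Phi_sF_\theta(y)-F_\theta(y)-a(s)|\le C(s+t+1)^{3/5}.
\]
Hence $2^{-n}a(2^nt)$ converges as $n\to\infty$, and for $t\ge1$ the limit is within $Ct^{3/5}$ of $a(t)$. The limit is additive in $t$ and bounded by $Ct$ in absolute value, so it is linear.
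\end{proof}

\begin{lemma}\label{lem:A3}
Fix $s>0$. As $t\to\infty$, the total variation distance between the laws of $\Phi_th(0)$ and $\Phi_{t+s}h(0)$ tends to zero, uniformly in $h$.
\end{lemma}

\begin{proof}
At each time $u\in[0,t]$, multiply all rates by $1+\eps(u)$, where
\[
\eps(u)=\frac{s}{(t-u+1)\log(t+1)},\qquad\int_0^t\eps(u)\,du=s .
\]
The height at $(0,t)$ for the modified noise has the law of $\Phi_{t+s}h(0)$. Fix $K$, and consider the rings whose support meets the cone $\{(y,u):|y|\le\kappa(t-u)+K\}$. The relative entropy of their modified law with respect to the original one is at most
\[
C_K\int_0^t\eps(u)^2(t-u+1)\,du=\frac{C_Ks^2}{\log(t+1)} .
\]
So the two noises can be coupled to agree on the cone with probability $1-o(1)$. By \eqref{eq:cone}, the two heights at $(0,t)$ then coincide with probability at least $1-Ce^{-K/C}-o(1)$. Let $K\to\infty$.
\end{proof}

\end{document}
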